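\documentclass[11pt]{amsart}

\title{Sumsets of Scales and Pinned Distance Sets in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\N{\mathbb{N}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\U{\mathcal{U}}
\def\cR{\mathcal{R}}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}

\begin{abstract}
Let $d\ge 3$, and let $E\subset\R^d$ be a Borel set with $\dim_H(E)>d/2$. We prove that for some $x\in E$ the set $\Delta_x(E)$ of distances from $x$ to $E$ satisfies
\[
\dim_H(\Delta_x(E))\ge\begin{cases}7/8&\text{if $d$ is odd,}\\ 11/12&\text{if $d$ is even.}\end{cases}
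\]
The bounds in the literature are $2/3$ for $d=3,4$, and $(d+2)/(2d+2)$ for $d\ge5$.

The proof differentiates two-parameter complexity functions. This gives one inequality for each precision at which the distance fails to gain information, and we combine these inequalities using Besicovitch's argument for the density of a sumset.
\end{abstract}
\maketitle

\section{Introduction}
This paper is about the set of distances from a single point to a fractal set. For $E\subseteq\R^d$ and $x\in\R^d$, write
\[
\Delta_x(E):=\{|x-y|\mid y\in E\}.
\]
Suppose that $E$ is Borel and that its dimension exceeds Falconer's threshold $d/2$ \cite{Falconer85}. How large can we make $\Delta_x(E)$ by choosing the pin $x\in E$ well?

The pinned Falconer conjecture predicts positive Lebesgue measure, and hence dimension one. Our main theorem is the following lower bound, which makes no regularity assumption on $E$.

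\begin{theorem}\label{thm:main}
Let $d\ge3$, and let $E\subseteq\R^d$ be a Borel set with $\dim_H(E)>d/2$. Then there is an $x\in E$ such that
\[
\dim_H(\Delta_x(E))\ge\begin{cases}7/8&\text{if $d$ is odd,}\\ 11/12&\text{if $d$ is even.}\end{cases}
\]
\end{theorem}

The unpinned conjecture was recently settled in \cite{OpenAI}; see also \cite{BIY,ILLLR}. That theorem concerns the union of the sets $\Delta_x(E)$ and does not provide a pin. Pinned distance sets of full dimension are known under additional hypotheses: when $E$ has equal Hausdorff and packing dimension, by Shmerkin and Wang \cite{ShmWan}, and when the pins carry a spread-out measure, by Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ}. For general planar sets, Stull \cite{Stull} obtained the bound $3/4$, which Iosevich and Yavicoli \cite{IosYav} raised to $0.7813\ldots$. For general sets in $\R^d$, Du, Ou, Ren and Zhang \cite{DORZ} obtained $(d+2)/(2d+2)$, which decreases to $1/2$ as $d$ grows. The closest earlier result, and our starting point, is due to Cs\"ornyei and Stull.

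\begin{theorem}[\cite{CsoStu}]
If $d\in\{3,4\}$ and $E\subseteq\R^d$ is Borel with $\dim_H(E)>d/2$, then $\sup_{x\in E}\dim_H(\Delta_x(E))\ge2/3$.
\end{theorem}

Thus Theorem \ref{thm:main} reduces the gap to the conjectured dimension from $1/3$ to $1/8$ in $\R^3$, and from $1/3$ to $1/12$ in $\R^4$. It also applies when $d\ge5$, where the incidence bound of \cite{CsoStu} is not available at the threshold $d/2$.

\medskip
The arguments of \cite{KelShm,Stull,CsoStu} cut the range of precisions into intervals on which the distance can be linearized. We proceed differently. We fix a typical pair $x,y\in E$, pass to limits of complexity functions of two variables, and work at their points of differentiability. There, every set we meet is regular.

In Section \ref{sec:local} we prove two inequalities between the derivatives. The first, Proposition \ref{prop:mirror}, applies at a precision $r$ at which $|x-y|$ gains information at a rate less than one. For each $p<r$, consider the rate at which $y$ gains information at precision $p$ once the distance is known, and the rate at which $x$ gains information at precision $r-p$ in the directions transverse to $x-y$. These two rates add up to at most $d-1$. If all of the information in $x$ were transverse, integrating in $p$ would show that no such $r$ exists. The obstruction is the information of $x$ along the line through $x$ and $y$, which we call radial. The second inequality, Proposition \ref{prop:radial}, shows that radial information is always accompanied by a large amount of transverse information. It rests on the Furstenberg set estimate of Ren and Wang \cite{RenWan}.

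In Section \ref{sec:sumsets} we use the fact that a distance of low dimension has many such precisions $r$. Together they force a sumset of two sets of precisions to avoid a third set. We quantify this with a weighted, continuous form of Besicovitch's inequality for the density of a sum of sequences \cite{Besicovitch}, a forerunner of Mann's $\alpha+\beta$ theorem \cite{Mann}. In Section \ref{sec:distances} we put these results together.

\medskip
Several ingredients have precedents. Limits of one-variable complexity functions are used in \cite{IosYav}, and submodular branching functions of several variables are used by Cohen, Pohoata and Zakharov \cite{CPZ}. The pairing of precision $p$ in $y$ with precision $r-p$ in $x$ is present in the bisector argument of \cite{Stull}. The reduction to the plane by generic slices and projections follows \cite{CCLLMS,CsoStu}.

We emphasize that we do not prove the pinned conjecture, and we have no reason to think that our constants are optimal. All of the loss in our argument comes from radial information.

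\section{Preliminaries}

\subsection{Planar incidences}
A finite non-empty set $P\subset\delta\Z^l$ is a $(\delta,t,C)$-set if every ball of radius $r\ge\delta$ contains at most $Cr^t|P|$ of its points. We apply the same term to families of dyadic $\delta$-squares, through their corners, and to families of dyadic $\delta$-tubes, through their slopes and intercepts.

\begin{theorem}[\cite{RenWan}, Theorem 4.1]\label{thm:RW}
Given $\eps>0$, $u\in(0,1]$ and $t\in(0,2]$, there is an $\eta>0$ with the following property for all small $\delta$. Let $P$ be a $(\delta,t,\delta^{-\eta})$-set of $\delta$-squares in $[0,1]^2$. Assign to each square a $(\delta,u,\delta^{-\eta})$-set of $\sim M$ tubes that meet it. Then the total number of distinct tubes is
\[
\gtrsim_\eps \delta^{-\min\{t,\frac{t+u}2,1\}+\eps}M.
\]
\end{theorem}

\subsection{Normalized complexity}\label{ssec:normalized}
We write $K^A(\,\cdot\mid\cdot\,)$ for prefix Kolmogorov complexity relative to an oracle $A$. For a point $z$, we let $K^A_n(z)$ be the complexity of the dyadic cube of side $2^{-n}$ containing $z$, and we put $\dim^A(z)=\liminf_n K_n^A(z)/n$. The point-to-set principle \cite{LutLut} states that
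\begin{equation}\label{eq:p2s}
\dim_H(X)=\min_A\sup_{z\in X}\dim^A(z).
\end{equation}
The minimum is attained by any $A$ relative to which $X$ is computably compact \cite{Hitchcock}.

To dispose of error terms, fix an oracle $A$ and a non-principal ultrafilter $\U$ on $\N$. A \emph{variable} is a sequence $V=(V^{(n)})_n$ of strings of length $O(n)$. For variables $V,Z$ set
\[
H(V\mid Z):=\lim_{n\to\U}\frac1nK^A(V^{(n)}\mid Z^{(n)}).
\]
Conditioning can only decrease $H$, and the symmetry of information becomes the exact chain rule $H(V,V'\mid Z)=H(V\mid Z)+H(V'\mid V,Z)$. We say that $Z$ \emph{determines} $V$ if $H(V\mid Z)=0$. Two variables are \emph{equivalent given $Z$} if each of them, together with $Z$, determines the other.

From now on $\delta=2^{-n}$. A \emph{bounded vector} is a bounded sequence $z=(z^{(n)})_n$ in a Euclidean space. For $r\in[0,1]$, the variable $z_r$ is obtained by truncating the coordinates of $z^{(n)}$ after $\lfloor rn\rfloor$ binary digits. Any data from which $z$ can be computed up to an error $O(\delta^r)$ determines $z_r$. We suppress the index $n$ and the rounding of $rn$; specifying finitely many such integers costs only $O(\log n)$ bits.

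\subsection{Algorithmic projection results}
We need three projection theorems in this language. They correspond to Falconer's exceptional set estimate \cite{Falconer82}, to the Marstrand--Mattila theorem, and to Theorem \ref{thm:RW}. In each case $F$ is a function of two bounded vectors $z,\omega$, and $\gamma$ is a function of two exponents $t,u\ge0$.
\begin{itemize}
\item[(a)] $z\in\R^d$, $\omega\in\R^{d-1}$, $F=(1,\omega)\cdot z$, and $\gamma=\min\{1,t+u-(d-1)\}$.
\item[(b)] $z\in\R^l$, $\omega$ is an $i\times l$ matrix, $F=\omega z$, $u=il$, and $\gamma=\min\{t,i\}$.
\item[(c)] $z\in\R^2$, $\omega\in\R$, $F=(1,-\omega)\cdot z$, $t\in(0,2]$, $u\in(0,1]$, and $\gamma=\min\{t,\frac{t+u}2,1\}$.
\end{itemize}

\begin{proposition}\label{prop:proj}
In each of the cases (a)--(c), for every $\eps>0$ there is an $\eta>0$ such that the following holds for all $\tau\in(0,1]$ and all variables $Z$. If $H(z_\tau\mid\omega_\tau,Z)=H(z_\tau\mid Z)$ and
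\[
H(z_r\mid Z)\ge tr-\eta\tau,\qquad H(\omega_r\mid Z)\ge ur-\eta\tau\qquad(0\le r\le\tau),
\]
then $H(F_\tau\mid\omega_\tau,Z)\ge(\gamma-\eps)\tau$.
\end{proposition}

\begin{proof}
We first pass to finite sets by an enumeration argument, as in \cite{CsoStu}. All statements below hold for a set of $n$ belonging to $\U$. Put $\bar\delta=\delta^\tau$. Let $P$ consist of the points $\zeta$ of the $\bar\delta$-grid, in a fixed bounded box, such that
\[
K^A(\zeta\mid\zeta_r,Z)\le K^A(z_\tau\mid z_r,Z)\quad\text{for all }r\in\eta\tau\Z\cap[0,\tau].
\]
This set contains $z_\tau$, and it can be enumerated from $Z$ and $O(\log n)$ further bits. Together with the condition for $r=0$, this gives $\log|P|=K^A(z_\tau\mid Z)+O(\log n)$. For each of the listed $r$, a dyadic cube of side $\delta^r$ contains at most $2^{K^A(z_\tau\mid z_r,Z)+1}\le\bar\delta^{-2\eta}\delta^{tr}|P|$ points of $P$. So $P$ is a $(\bar\delta,t,\bar\delta^{-O(\eta)})$-set. In the same way we get a $(\bar\delta,u,\bar\delta^{-O(\eta)})$-set $\Omega$ containing $\omega_\tau$.

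Let $\log T=K^A(F(z_\tau,\omega_\tau)_\tau\mid\omega_\tau,Z)$, and let $\mathcal G$ be the set of pairs $(\zeta,\omega')\in P\times\Omega$ with $K^A(F(\zeta,\omega')_\tau\mid\omega',Z)\le\log T$. This set is enumerable in the same sense, and it contains $(z_\tau,\omega_\tau)$. By the independence hypothesis, $|\mathcal G|\ge\bar\delta^{\eta}|P||\Omega|$. For each $\omega'$, the values $F(\zeta,\omega')$ with $(\zeta,\omega')\in\mathcal G$ lie in $O(T)$ cubes of side $\bar\delta$. We must show that $T\ge\bar\delta^{-\gamma+\eps}$.

In case (c), at least $\bar\delta^\eta|P|/2$ points $\zeta$ belong to at least $\bar\delta^\eta|\Omega|/2$ pairs in $\mathcal G$. For each of them choose $\lceil\bar\delta^\eta|\Omega|/2\rceil$ such pairs, and take the tubes containing the level lines of $F(\cdot,\omega')$ through $\zeta$. There are $O(T|\Omega|)$ tubes in total. After a rescaling by a constant, Theorem \ref{thm:RW} with $\eps/2$ gives the claim.

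In cases (a) and (b), let $\mu$ and $\nu$ be the normalized counting measures on $P$ and $\Omega$, and let $q$ be the $(\mu\times\mu\times\nu)$-measure of the triples with $|F(\zeta,\omega')-F(\zeta',\omega')|\lesssim\bar\delta$. By Cauchy--Schwarz, $q\gtrsim\bar\delta^{2\eta}/T$. It is therefore enough to show that $q\le\bar\delta^{\gamma-O(\eta)}$.

In case (b), for fixed $\zeta\ne\zeta'$ the relevant $\omega'$ have $\nu$-measure at most $\bar\delta^{-O(\eta)}(\bar\delta/|\zeta-\zeta'|)^i$. Summing over dyadic values of $|\zeta-\zeta'|$ and adding the diagonal gives the bound. In case (a),
\[
q\lesssim\bar\delta\int\!\!\int_{|\xi|\le1/\bar\delta}|\widehat\mu(\xi,\xi\omega')|^2\,d\xi\,d\nu(\omega').
\]
For $|\xi|\sim R\ge1$, the image of $d\xi\,d\nu$ gives each unit ball mass at most $\bar\delta^{-O(\eta)}R^{-u}$. As $\mu$ has bounded support, $|\widehat\mu|^2$ is dominated by its convolution with a fixed rapidly decaying function. Also $\int_{B(0,R)}|\widehat\mu|^2\le\bar\delta^{-O(\eta)}R^{d-t}$. Hence $q\le\bar\delta^{1-O(\eta)}\sum_RR^{d-t-u}$, where the sum is over dyadic $1\le R\le1/\bar\delta$. This is the required bound.
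\end{proof}

We will let $\tau\to0$, and allow the vectors and variables to depend on $\tau$. Error terms $o(\tau)$ are always uniform over the precisions in $[0,\tau]$.

\begin{lemma}\label{lem:slice}
Let $1\le k\le d-1$. Suppose that for each small $\tau$ we have a variable $Z$ and a bounded vector $\xi\in\R^{d-1}$ with $H(\xi_r\mid Z)=tr+o(\tau)$ for $r\le\tau$. Let $M=M_\tau$ be a $k\times(d-1)$ matrix with entries in $[0,1)$ such that $H(M\mid\xi_\tau,Z)=k(d-1)\tau$. Write $L$ for the first $k-1$ rows of $M$, and $L'$ for its last row. Then, for $r\le\tau$,
\[
H\big((L'\xi)_r\mid(L\xi)_\tau,M,Z\big)\ge\big(\min\{t,k\}-\min\{t,k-1\}\big)r-o(\tau),
\]
and for $r=\tau$ equality holds up to $o(\tau)$.
\end{lemma}

\begin{proof}
Let $M^*$ be $L$ or $M$, and let $i$ be its number of rows. For $r\le r'\le\tau$ we have
\begin{equation}\label{eq:marstrand}
H\big((M^*\xi)_{r'}\mid\xi_r,M,Z\big)=\min\{t,i\}(r'-r)+o(\tau).
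\end{equation}
The upper bound is trivial. The lower bound is Proposition \ref{prop:proj}(b) applied to $\delta^{-r}(\xi-\xi_r)$ at precision $r'-r$; it is only needed when $r'-r$ is at least a fixed multiple of $\tau$. The digits of $M$ not used in that application are independent of everything else, so they may be added to the condition.

By the chain rule and \eqref{eq:marstrand},
\begin{align*}
H\big((L'\xi)_r,(L\xi)_\tau\mid M,Z\big)&\ge H\big((M\xi)_r\mid M,Z\big)+H\big((L\xi)_\tau\mid\xi_r,M,Z\big)\\
&=\min\{t,k\}r+\min\{t,k-1\}(\tau-r)+o(\tau),
\end{align*}
with equality when $r=\tau$. Now subtract $H((L\xi)_\tau\mid M,Z)$, which equals $\min\{t,k-1\}\tau+o(\tau)$.
\end{proof}

\subsection{Reduction to a pair of points}
For the rest of the paper, $d\ge3$ and
\[
s=\frac d2,\qquad a=\lfloor s\rfloor+1-s,\qquad
\kappa=\begin{cases}1/8&\text{if $d$ is odd,}\\1/12&\text{if $d$ is even.}\end{cases}
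\]
So $a=1/2$ for odd $d$ and $a=1$ for even $d$. We will deduce Theorem \ref{thm:main} from the following statement, by the method of \cite{Stull,CsoStu}.

\begin{theorem}\label{thm:eff}
Let $A$ be an oracle, let $x,y\in\R^d$ be distinct, and let $e=\frac{y-x}{|y-x|}$. Assume that
\begin{itemize}
\item[(i)] $\dim^{A,x}(e)>s$ and $\dim^{A,y}(e)>s$;
\item[(ii)] $K_n^{A,x}(y)\ge K_n^A(y)-o(n)$.
\end{itemize}
Then $\dim^{A,x}(|x-y|)\ge1-\kappa$.
\end{theorem}

Pairs satisfying (i) are supplied by Ren's radial projection theorem. Write $\pi_x(y)=\frac{y-x}{|y-x|}$.

\begin{proposition}[\cite{Ren}, Proposition 9.1]\label{prop:Ren}
Let $1\le k\le d-1$, $t\in(k-1,k]$ and $\eta>0$. Let $\mu,\nu$ be probability measures on $\R^d$ with finite $t$-energy and disjoint compact supports, both vanishing on every $k$-plane. Then $\mu$-almost every $x$ satisfies $\dim_H(\pi_xY)\ge t-\eta$ for all Borel sets $Y$ with $\nu(Y)>0$.
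\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $k=\lfloor s\rfloor+1\le d-1$ and fix $t$ with $s<t<\min\{k,\dim_H(E)\}$. Choose probability measures $\mu,\nu$ of finite $t$-energy with disjoint compact supports in $E$.

Suppose that one of them gives positive mass to a $k$-plane $V$. Then $\dim_H(E\cap V)>s\ge(k+1)/2$. The theorem of Peres and Schlag \cite{PerSch} states that a Borel subset of $\R^k$ of dimension greater than $(k+1)/2$ contains a pin whose distance set has positive measure, so we are done.

Otherwise Proposition \ref{prop:Ren} applies. Choose $A$ so that $Y=\operatorname{supp}\nu$ is computably compact relative to $A$, and so that $A$ encodes the $\nu$-measures of the dyadic cubes. By \eqref{eq:p2s}, the image under $\pi_x$ of the Borel set $\{y\in Y\mid\dim^{A,x}(\pi_xy)\le s\}$ has dimension at most $s$. So this set is $\nu$-null for $\mu$-almost every $x$. By symmetry and Fubini's theorem, (i) holds for $(\mu\times\nu)$-almost every pair.

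Let $Q_n(y)$ be the dyadic cube of side $2^{-n}$ containing $y$. We have $K^A_n(y)\le-\log\nu(Q_n(y))+O(\log n)$. For each $x$, Kraft's inequality and the Borel--Cantelli lemma show that $\nu$-almost every $y$ satisfies $K_n^{A,x}(y)\ge-\log\nu(Q_n(y))-2\log n$ for all large $n$. So (ii) also holds for almost every pair.

Fix a pair satisfying (i) and (ii). The set $\Delta_x(Y)$ is computably compact relative to $(A,x)$, and therefore
\[
\dim_H(\Delta_x(E))\ge\dim^{A,x}(|x-y|)\ge1-\kappa.\qedhere
\]
\end{proof}

\section{Derivatives of complexity functions}\label{sec:local}
Fix $A,x,y,e$ as in Theorem \ref{thm:eff}, and let $D=|x-y|^2$. Choose $\U$ so that $K_n^{A,x}(D)/n$ tends to $\dim^{A,x}(|x-y|)$ along $\U$. Recall that $x_1$ and $y_1$ denote $x$ and $y$ to within $\delta$. For arguments in $[0,1]$, define
\[
J(p,r)=H(y_p,D_r\mid x_1),\qquad G(b,c)=H(e_b,x_c\mid y_1),\qquad\theta(l)=H(e_l\mid x_1).
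\]
These functions are Lipschitz and non-decreasing in each argument. When $c\le b$, the data $(e_b,x_c)$ places $x$ in a tube of radius $\delta^b$ and length $\delta^c$ that points towards $y$. So $\partial_bG$ is the transverse rate of $x$, and $\partial_cG$ is its radial rate.

\begin{lemma}\label{lem:basic}
The following hold.
\begin{itemize}
\item[(i)] The increments of $J$ in either argument are non-increasing functions of the other argument. The same is true of $G$.
\item[(ii)] If $p\le p'\le r$, then $J(p',r)-J(p,r)\le\theta(p')-\theta(p)\le(d-1)(p'-p)$. Moreover $\partial_bG\le d-1$, and $\partial_cG\le1$ when $c<b$.
\item[(iii)] There is an $s_1>s$ with $\theta(l)\ge s_1l$ for all $l$. Also $J(p,p)\ge sp$ and $G(b,c)\ge sb$.
\item[(iv)] $J(0,1)\le\dim^{A,x}(|x-y|)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) holds because conditioning decreases $H$. For (ii), $y_{p'}$ and $e_{p'}$ are equivalent given $(D_r,x_1)$, so $H(y_{p'}\mid y_p,D_r,x_1)\le H(e_{p'}\mid e_p,x_1)$. The other bounds in (ii) come from counting cubes on a sphere or along a line. Part (iii) follows from hypothesis (i) of Theorem \ref{thm:eff}, since $(y_p,x_1)$ determines $e_p$. Finally, hypothesis (ii) of that theorem gives
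\[
H(y_1)\le\dim^{A,x}(|x-y|)+H(y_1\mid D_1,x_1),
\]
while $H(y_1)\ge H(y_1\mid x_1)=J(0,1)+H(y_1\mid D_1,x_1)$. This proves (iv).
\end{proof}

We say that a variable $Z$ \emph{separates} if $H(y_1\mid x_1,Z)=H(y_1\mid Z)$. This notion is symmetric in $x$ and $y$. The empty variable separates, by hypothesis (ii) of Theorem \ref{thm:eff}. We will repeatedly use the following consequence of the chain rule, and its counterpart with $x$ and $y$ exchanged:
\begin{equation}\label{eq:sep}
\parbox{0.82\textwidth}{if $Z$ separates and $(y_1,Z)$ determines $V$, then $(Z,V)$ separates and $H(V\mid Z)=H(V\mid x_1,Z)$.}
\end{equation}

\subsection{Precisions at which the distance loses information}

\begin{proposition}\label{prop:mirror}
Let $b>0$, $0\le c\le b$ and $p>b-c$, and assume that $r:=b+p<1$. Suppose that $J$ is differentiable at $(p,r)$ and that $\partial_bG(b,c)$ exists. If $\partial_rJ(p,r)<1$, then
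\[
\partial_pJ(p,r)+\partial_bG(b,c)\le d-1.
\]
\end{proposition}

\begin{proof}
Let $0<\tau\le\min\{b,\,p-(b-c),\,1-r\}$. Regard $y_p$ as a point, and write
\[
y_p-x=Rf,\qquad h=y-y_p,
\]
where $f$ is a unit vector and $R\sim1$. From $f_b$ compute a unit vector $v$ with $|f-v|\lesssim\delta^b$. Let $\Pi$ be the orthogonal projection onto $v^\perp$, which we identify computably with $\R^{d-1}$. From $(x_c,y_p)$ compute a number $R_0\sim1$ with $|R-R_0|\lesssim\delta^c$. Put
\[
\phi=v\cdot h+\frac{|h|^2}{2R_0},\qquad Z=(y_p,x_c,f_b,\phi_r).
\]
Adding the four entries one at a time and using \eqref{eq:sep}, we see that $Z$ separates. Define the bounded vectors
\[
z=\big(\delta^{-r}(\phi-\phi_r),\,\delta^{-p}\Pi h\big)\in\R^d,\qquad\omega=\delta^{-b}\Pi f\in\R^{d-1},
\]
and let $F=(1,\omega)\cdot z$. Then $(y_1,Z)$ determines $z_\tau$, and $(x_1,Z)$ determines $\omega_\tau$. In particular, $z_\tau$ and $\omega_\tau$ are independent given $Z$.

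We have $D=R^2+2Rf\cdot h+|h|^2$ and $f\cdot v=1+O(\delta^{2b})$. Therefore
\begin{equation}\label{eq:expand}
\begin{aligned}
\frac{D-R^2}{2R}&=\phi+\Pi f\cdot\Pi h+O(\delta^{2b+p}+\delta^{c+2p})\\
&=\phi_r+\delta^rF+O(\delta^{r+\tau}).
\end{aligned}
\end{equation}
Let $0\le t\le\tau$. By \eqref{eq:expand}, $(Z,F_t)$ is equivalent to $(y_p,D_{r+t})$ given $x_1$. Since $v\cdot h=\phi_r+O(\delta^{p+\tau})$, it also follows that $(Z,z_t)$ is equivalent to $(y_{p+t},D_{r+t})$ given $x_1$.

Next, $e$ is the direction of $f+h/R$, and $f$ is the direction of $e-h/|x-y|$. From $(y_1,x_c)$ we know both $h/R$ and $h/|x-y|$ up to an error $O(\delta^{p+c}+\delta)=O(\delta^{b+\tau})$. So $(Z,\omega_t)$ is equivalent to $(e_{b+t},x_c)$ given $y_1$.

These three equivalences and \eqref{eq:sep} give
\begin{align*}
H(z_t\mid Z)&=J(p+t,r+t)-J(p,r),\\
H(\omega_t\mid Z)&=G(b+t,c)-G(b,c),\\
H(F_\tau\mid\omega_\tau,Z)&=J(p,r+\tau)-J(p,r).
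\end{align*}
Letting $\tau\to0$ in Proposition \ref{prop:proj}(a), we obtain
\[
\partial_rJ\ge\min\{1,\ \partial_pJ+\partial_rJ+\partial_bG-(d-1)\}.
\]
Since $\partial_rJ<1$, the proposition follows.
\end{proof}

\subsection{Radial information}

\begin{proposition}\label{prop:radial}
Let $0<c<b<1$ and $l=b-c$. Suppose that $G$ is differentiable at $(b,c)$ and that $\theta$ is differentiable at $l$. If $\partial_cG(b,c)>0$, then
\[
\partial_bG(b,c)\ge\min\big\{\lceil\theta'(l)\rceil,\ \theta'(l)+\partial_cG(b,c)\big\}.
\]
\end{proposition}

\begin{proof}
Write $w=\partial_bG(b,c)$, $\rho=\partial_cG(b,c)$, $u=\theta'(l)$ and $k=\lceil u\rceil$. We may assume that $u>0$ and $w<k$. We must prove that $w\ge u+\rho$.

From $e_l$ compute a unit vector $v$ with $|v-e|\lesssim\delta^l$, and let $\Pi$ be the projection onto $v^\perp\cong\R^{d-1}$. Put
\[
Z=Z(l)=\big(x_c,\,e_l,\,(\Pi x)_{c+l}\big).
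\]
From $Z$ we can compute a point $x^\circ$ for which the vectors
\[
z'=\delta^{-b}\Pi(x-x^\circ),\qquad z''=\delta^{-c}\,v\cdot(x-x^\circ),\qquad\omega=\delta^{-l}\frac{\Pi e}{v\cdot e}
\]
are bounded. Let $F=z'-z''\omega$. Since $y-x$ is parallel to $e$,
\begin{equation}\label{eq:tube}
\Pi(y-x^\circ)=\delta^bF+\big(v\cdot(y-x^\circ)\big)\frac{\Pi e}{v\cdot e}.
\end{equation}
So $(y_1,Z)$ determines $e_b$. Conversely, $\Pi x=\Pi y-|x-y|\Pi e$ shows that $(y_1,x_c,e_b)$ determines $Z$.

We claim that $Z$ separates. The variable $Z(0):=x_c$ separates. Suppose that $Z(l')$ separates and that $l'<l''\le\min\{l,l'+c\}$. By the previous paragraph (or trivially, if $l'=0$), $(y_1,Z(l'))$ determines $e_{l''}$. In turn, $(x_1,e_{l''})$ determines $Z(l'')$, and $Z(l'')$ determines $Z(l')$. So $Z(l'')$ separates by \eqref{eq:sep}. The claim follows after finitely many steps.

Let $0\le t,t'\le\tau\le\min\{c,l,1-b\}$. Then $(y_1,Z)$ determines $\omega_\tau$, and $(x_1,Z)$ determines $(z'_\tau,z''_\tau)$. Given $x_1$, the variable $(Z,\omega_t)$ is equivalent to $e_{l+t}$. Given $y_1$, the variable $(Z,F_t,z''_{t'})$ is equivalent to $(e_{b+t},x_{c+t'})$, by \eqref{eq:tube}. Hence \eqref{eq:sep} gives
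\begin{equation}\label{eq:rates}
H(\omega_t\mid Z)=ut+o(\tau),\qquad H(F_t,z''_{t'}\mid\omega_\tau,Z)=wt+\rho t'+o(\tau).
\end{equation}

We now slice down to the plane. Choose a $k\times(d-1)$ matrix $M=M_\tau$ with entries in $[0,1)$ whose complexity given $(x_1,y_1)$ is maximal, and let $L,L'$ be as in Lemma \ref{lem:slice}. Then $(Z,M)$ separates. As $LF=Lz'-z''L\omega$, two applications of \eqref{eq:sep} show that
\[
Z'=\big(Z,M,(L\omega)_\tau,(LF)_\tau\big)
\]
separates. Consider the planar point $\zeta=(L'z',z'')$ and the slope $L'\omega$. At precision $\tau$ they are independent given $Z'$, and $(1,-L'\omega)\cdot\zeta=L'F$.

Put $u_0=u-k+1\in(0,1]$ and $w_0=\max\{0,w-k+1\}<1$. Apply Lemma \ref{lem:slice} to $\omega$ given $Z$, and to $F$ given $(\omega_\tau,Z)$. By \eqref{eq:rates} and \eqref{eq:sep}, we get
\begin{align*}
H\big((L'\omega)_t\mid Z'\big)&=H\big((L'\omega)_t\mid(L\omega)_\tau,M,Z\big)\ge u_0t-o(\tau),\\
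H\big((L'F)_\tau\mid(L'\omega)_\tau,Z'\big)&=H\big((L'F)_\tau\mid\omega_\tau,Z'\big)=w_0\tau+o(\tau),
\end{align*}
and
\begin{align*}
H(\zeta_t\mid Z')&=H\big((L'F)_t,z''_t\mid\omega_\tau,Z'\big)\\
&\ge H\big((L'F)_t\mid\omega_\tau,Z'\big)+H(z''_t\mid F_\tau,\omega_\tau,M,Z)\\
&\ge(w_0+\rho)t-o(\tau).
\end{align*}
Proposition \ref{prop:proj}(c) now yields
\[
w_0\ge\min\Big\{w_0+\rho,\ \frac{w_0+\rho+u_0}2,\ 1\Big\}.
\]
Since $\rho>0$ and $w_0<1$, this forces $w_0\ge u_0+\rho$, which means that $w\ge u+\rho$.
\end{proof}

\section{Sumsets of scales}\label{sec:sumsets}
This section does not involve complexity. We write $|X|$ for the Lebesgue measure of $X\subseteq\R$, and $t_+=\max\{t,0\}$. Fix $N>0$ and a measurable set $S\subseteq[0,N]$ such that
\begin{equation}\label{eq:schnirelmann}
|S\cap[0,t]|\ge\kappa t\qquad(0\le t\le N).
\end{equation}
The next lemma adapts Besicovitch's argument for sequences of integers \cite{Besicovitch}.

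\begin{lemma}\label{lem:besicovitch}
Let $B,Q\subseteq[0,N]$ have positive measure, and suppose that $t+b\notin Q$ for almost every $(t,b)\in S\times B$. If the interval $I=[\essinf B,\esssup Q]$ is non-empty, then
\[
|B\cap I|+|Q\cap I|\le(1-\kappa)|I|.
\]
\end{lemma}

\begin{proof}
Replace $B$ and $Q$ by their sets of density points. If $b\in B$ and $q\in Q$, then $|(B+t)\cap Q|>0$ for all $t$ close to $q-b$. So $S$ has measure zero in a neighborhood of $q-b$. It follows that $S\cap(Q-B)$ is null and, by \eqref{eq:schnirelmann}, that $B\cap Q=\emptyset$.

We may assume that $|I|>0$. It is enough to prove the bound for compact subsets $B'\subseteq B\cap I$ and $Q'\subseteq Q\cap I$ such that the first point of $B'\cup Q'$ is in $B'$ and the last is in $Q'$. Two disjoint compact sets alternate only finitely often. So they split into non-empty compact pieces $B_1<Q_1<B_2<Q_2<\dots$, and the intervals $I_i=[\min B_i,\max Q_i]$ are disjoint.

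The set $Q_i-B_i$ contains $\min Q_i-B_i$ and $Q_i-\min B_i$, which share only one point. It is contained in $[0,|I_i|]$, and it meets $S$ in a null set. By \eqref{eq:schnirelmann}, $|B_i|+|Q_i|\le(1-\kappa)|I_i|$. Now sum over $i$.
\end{proof}

\begin{corollary}\label{cor:weighted}
Let $w,v\colon[0,N]\to[0,d-1]$ be measurable. Suppose that $w(b)+v(t+b)\le d-1$ for almost every $(t,b)\in S\times[0,N]$ with $t+b\le N$. Define the non-decreasing functions
\[
W(b)=\esssup_{[0,b]}w,\qquad\Lambda(b)=d-1-\esssup_{[b,N]}v.
\]
Then
\[
\int_0^N\Big(v+\max\{w,\Lambda\}+\kappa(W-\Lambda)_+\Big)\le(d-1)N.
\]
\end{corollary}

\begin{proof}
For $0<\lambda<d-1$, let $B=\{w>\lambda\}$ and $Q=\{v>d-1-\lambda\}$. Partition $[0,N]$ into three sets: $I^+=\{\Lambda\ge\lambda\}$, $I=\{\Lambda<\lambda<W\}$, and the remainder $I^-$. The sets $Q\cap I^+$ and $B\cap I^-$ are null. If $I$ has positive length then, up to its endpoints, it is the interval in Lemma \ref{lem:besicovitch}. Hence
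\[
|Q|+|B\cup I^+|+\kappa|I|\le N.
\]
Integrating over $\lambda$ gives the result.
\end{proof}

\section{The complexity of the distance}\label{sec:distances}
We now prove Theorem \ref{thm:eff}. By Lemma \ref{lem:basic}(iv), it suffices to derive a contradiction from the assumption
\[
J(0,1)<1-\kappa,
\]
which we make throughout this section.

\subsection{An extremal pair of precisions}
Let
\[
\Phi(p,r)=J(p,r)-(s-1+\kappa)p-(1-\kappa)r.
\]
By continuity, $\Phi(p_1,1)<0$ for some $p_1>0$. Let $(p_0,r_0)$ minimize $\Phi$ on the triangle $p_1\le p\le r\le1$. Lemma \ref{lem:basic}(iii) gives $\Phi(p,p)\ge0$, so $N:=r_0-p_0$ is positive. Put
\begin{align*}
m(p)&=J(p_0+p,r_0)-J(p_0,r_0)\qquad(0\le p\le N),\\
\Gamma&=\{q\in(0,N)\mid\partial_rJ(p_0,p_0+q)<1\}.
\end{align*}
By Lemma \ref{lem:basic}(ii), $0\le m'\le d-1$. Minimality in the first argument gives
\begin{equation}\label{eq:m}
m(p)\ge(s-1+\kappa)p,\qquad\eta_0:=m(N)-(s-1+\kappa)N>0.
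\end{equation}
Minimality in the second argument gives $J(p_0,r_0)-J(p_0,r_0-t)\le(1-\kappa)t$, and hence
\begin{equation}\label{eq:Gamma}
|\Gamma\cap[N-t,N]|\ge\kappa t\qquad(0\le t\le N).
\end{equation}

\subsection{A nested family of tubes}
We reveal $x$ through tubes that are as long as Proposition \ref{prop:mirror} allows, for all precisions in $\Gamma$ at once. Let $\overline\Gamma$ be the support of Lebesgue measure restricted to $\Gamma$. It contains $N$, by \eqref{eq:Gamma}. For $b\in[0,N]$, let
\[
j(b)=\min(\overline\Gamma\cap[b,N])-b.
\]
Take $\eps>0$ with $\eps<\min\{p_0,\,\eta_0,\,(s_1-s)p_0/(d-1)\}$, and set
\[
\psi(b)=\Big(\sup_{0\le b'\le b}\big(b'-j(b')\big)-p_0+\eps\Big)_+.
\]
For $b'\ge b$ we have $b'-j(b')\le b-j(b)+2(b'-b)$. So $\psi$ is non-decreasing and $2$-Lipschitz, and it is constant just to the right of any $b$ at which the supremum exceeds $b-j(b)$. Also $\psi(0)=0$, $\psi(b)<b$ for $b>0$, and
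\begin{equation}\label{eq:length}
b-\psi(b)\le p_0+j(b)-\eps,\quad\text{with equality if }\psi'(b)>0.
\end{equation}
By the theorems of Rademacher and Fubini, we can choose $\eps$ so that $G$ is differentiable at $(b,\psi(b))$ for almost every $b$ with $\psi(b)>0$. Define, almost everywhere,
\[
w(b)=\partial_bG(b,\psi(b))\in[0,d-1].
\]

\begin{lemma}\label{lem:mirror}
For almost every $(q,b)$ with $q\in\Gamma$ and $0<b<q$,
\[
m'(q-b)+w(b)\le d-1.
\]
Consequently, for every $q\in\overline\Gamma$ and all $0\le\alpha\le\beta\le q$,
\begin{equation}\label{eq:mirrorInt}
m(q-\alpha)-m(q-\beta)+\int_\alpha^\beta w\le(2s-1)(\beta-\alpha).
\end{equation}
\end{lemma}

\begin{proof}
Let $p=p_0+q-b$ and $r=p_0+q$. For almost every such pair, $q\in\overline\Gamma$ and $J$ is differentiable at $(p,r)$. Then $j(b)\le q-b$, so $b-\psi(b)<p$ by \eqref{eq:length}. Lemma \ref{lem:basic}(i) gives $\partial_rJ(p,r)\le\partial_rJ(p_0,r)<1$ and $m'(q-b)\le\partial_pJ(p,r)$. The first claim now follows from Proposition \ref{prop:mirror}. Integrating it gives \eqref{eq:mirrorInt} for almost every $q\in\Gamma$, and continuity extends this to $\overline\Gamma$.
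\end{proof}

We next record the radial information collected along $\psi$. For almost every $c\in(0,\psi(N))$ there is a unique $b(c)$ with $\psi(b(c))=c$, and the following hold:
\begin{itemize}
\item $\psi'(b(c))>0$, and $G$ is differentiable at $(b(c),c)$;
\item $G$ is differentiable at $(b,c)$ for almost every $b$;
\item $c$ is a Lebesgue point of $w$.
\end{itemize}
For these $c$ put $\rho(c)=\partial_cG(b(c),c)\in[0,1]$. By Lemma \ref{lem:basic}(iii), the chain rule and a change of variables,
\[
sb\le G(b,\psi(b))=\int_0^bw+\int_0^{\psi(b)}\rho.
\]
Choose a compact set $\cR$ of such points $c$, on which $\rho>0$, and outside which $\rho$ has integral at most $\eps$. Redefine $\rho$ to be zero on $[0,N]\setminus\cR$. Then
\begin{equation}\label{eq:frostman}
\int_0^b(w+\rho-s)\ge-\eps\qquad(0\le b\le N).
\end{equation}

\begin{lemma}\label{lem:radial}
If $c\in\cR$, then $w(c)\ge s+a\rho(c)$, and
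\[
\int_c^{c+l}w\ge\theta(l)\ge sl\qquad(0\le l\le b(c)-c).
\]
\end{lemma}

\begin{proof}
For almost every $b\in(c,b(c))$, Lemma \ref{lem:basic}(i) gives $w(b)\ge\partial_bG(b,c)$ and $\partial_cG(b,c)\ge\rho(c)>0$. By Proposition \ref{prop:radial},
\[
w(b)\ge\min\big\{\lceil\theta'(b-c)\rceil,\ \theta'(b-c)+\rho(c)\big\}.
\]
In particular $w(b)\ge\theta'(b-c)$, which gives the second claim. Where $\theta'(b-c)>s$, we get $w(b)\ge s+\min\{a,\rho(c)\}\ge s+a\rho(c)$. Since $\theta(l)\ge s_1l$ and $\theta'\le d-1$, the set $\{\theta'>s\}$ has positive lower density to the right of $0$. As $c$ is a Lebesgue point of $w$, the first claim follows.
\end{proof}

The function $b(\cdot)$ is continuous and increasing on $\cR$, and $b(c)-c\ge p_0-\eps$ by \eqref{eq:length}. So the union of the intervals $[c,b(c)]$, $c\in\cR$, is compact and has finitely many components. We call these components \emph{blocks}.

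Let $I$ be a block. Each component of $I\setminus\cR$ is an interval whose left endpoint $c$ is in $\cR$, and which is contained in $[c,b(c)]$. By Lemma \ref{lem:radial},
\begin{equation}\label{eq:gaps}
\text{$w-s$ has non-negative integral over each component of $I\setminus\cR$.}
\end{equation}
The next lemma says that every block ends with a long interval containing no radial information.

\begin{lemma}\label{lem:tail}
Let $I=[\alpha,\beta]$ be a block, let $c^*=\max(I\cap\cR)$, and let $l=\beta-c^*$. Then
\[
(1-2\kappa)\,l\ge\int_{I\cap\cR}(\kappa+a\rho).
\]
\end{lemma}

\begin{proof}
We have $\beta=b(c^*)$. So, writing $j=j(\beta)$, \eqref{eq:length} gives $l=p_0+j-\eps\ge j$. By Lemma \ref{lem:basic}(ii) and (iii), and the choice of $\eps$,
\[
\theta(l)\ge\theta(p_0)+m(j)-(d-1)\eps\ge sp_0+m(j)\ge s(l-j)+m(j).
\]
Use \eqref{eq:gaps} and the first claim of Lemma \ref{lem:radial} on $[\alpha,c^*]$, and the second claim on $[c^*,\beta]$. This gives
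\[
\int_Iw\ge s(|I|-l)+a\int_I\rho+\theta(l)\ge s(|I|-j)+a\int_I\rho+m(j).
\]
Insert this into \eqref{eq:mirrorInt} with $q=\beta+j\in\overline\Gamma$. The terms $m(j)$ cancel, and by \eqref{eq:m} we obtain
\[
(s-1+\kappa)(|I|+j)\le m(|I|+j)\le(s-1)|I|+sj-a\int_I\rho.
\]
Thus $\kappa|I|+a\int_I\rho\le(1-\kappa)j\le(1-\kappa)l$. Since $|I|\ge|I\cap\cR|+l$, the lemma follows.
\end{proof}

\subsection{Combining the inequalities}

\begin{proof}[Proof of Theorem \ref{thm:eff}]
By \eqref{eq:Gamma} and Lemma \ref{lem:mirror}, Corollary \ref{cor:weighted} applies to $S=N-\Gamma$, to $w$, and to $v(b)=m'(N-b)$. Let $W$ and $\Lambda$ be as in that corollary, extended to the endpoints by continuity, and put
\[
\overline w=\max\{w,\Lambda\},\qquad g=\kappa\big(1+(W-\Lambda)_+\big).
\]
We have $\int_0^Nv=(s-1+\kappa)N+\eta_0$ and $d-1=2s-1$. So the corollary says that
\begin{equation}\label{eq:upper}
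\int_0^N(\overline w-s+g)\le-\eta_0.
\end{equation}
We will show that this integral is at least $-\eps$. Since $\eps<\eta_0$, that is the desired contradiction.

\medskip
{\bf The weight.} On a block $[\alpha,\beta]$, let $\sigma$ be the constant $(s-\Lambda(\beta))_+$. Outside the blocks, let $\sigma=(s-\Lambda)_+$. Then $\sigma$ is non-increasing. Put
\[
\rho^*(b)=\esssup_{[0,b]}\rho,\qquad g_0=\kappa(\sigma+1+a\rho^*).
\]
Note that $\rho^*\ge\rho$ almost everywhere. Let $\chi=0$ where $\rho^*=0$. Elsewhere let $\chi=\min\{1,g_0/\sigma\}$, with $\chi=1$ if $\sigma=0$. Then $\chi$ is non-decreasing and takes values in $[0,1]$. Integrating \eqref{eq:frostman} by parts, we get
\[
\int_0^N(1-\chi)(w+\rho-s)\ge-\eps.
\]
We have $\overline w-s+g\ge(1-\chi)(w+\rho-s)+\Xi$, where
\[
\Xi:=\chi(\overline w-s)+g-(1-\chi)\rho.
\]
So it remains to prove that $\int_0^N\Xi\ge0$.

At a point where $\rho^*>0$ and $\sigma>0$, we have $W\ge s+a\rho^*$ by Lemma \ref{lem:radial}, and $\Lambda\le s-\sigma$. Therefore
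\begin{equation}\label{eq:g}
g\ge g_0\ge\chi\sigma\quad\text{wherever $\rho^*>0$ and $\sigma>0$.}
\end{equation}

\medskip
{\bf Outside the blocks.} Here $\rho=0$ and $\overline w-s\ge-\sigma$, so $\Xi\ge g-\chi\sigma$. This is non-negative, either by \eqref{eq:g} or because $\chi\sigma=0$.

\medskip
{\bf On a block.} Let $I$, $c^*$ and $l$ be as in Lemma \ref{lem:tail}. The function $\chi$ is constant on each component of $I\setminus\cR$. By \eqref{eq:gaps} and Lemma \ref{lem:radial}, $\int_I\chi(\overline w-s)\ge\int_{I\cap\cR}a\chi\rho$. Hence
\begin{equation}\label{eq:block}
\int_I\Xi\ge\int_Ig+\int_{I\cap\cR}\big((a+1)\chi-1\big)\rho.
\end{equation}
If $I\cap\cR$ is null, the right-hand side is non-negative. The same is true if $\sigma=0$ on $I$, since then $\chi=1$ almost everywhere on $I\cap\cR$.

In the remaining case, \eqref{eq:g} applies almost everywhere on $I\cap\cR$ and on $[c^*,c^*+l]$. As $g_0$ is non-decreasing on $I$, Lemma \ref{lem:tail} gives
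\[
\int_Ig\ge\int_{I\cap\cR}g_0+l\,g_0(c^*)\ge\int_{I\cap\cR}g_0\,T,\qquad T:=\frac{1-\kappa+a\rho}{1-2\kappa}.
\]
By \eqref{eq:block}, it is now enough to check that
\begin{equation}\label{eq:final}
g_0T+(a+1)\chi\rho\ge\rho\quad\text{almost everywhere on }I\cap\cR.
\end{equation}
This is clear where $\chi=1$. Where $\chi=g_0/\sigma$, the left-hand side is at least
\[
\kappa(1+a\rho+\sigma)\Big(T+\frac{(a+1)\rho}\sigma\Big)\ge\kappa\Big(\sqrt{(1+a\rho)T}+\sqrt{(a+1)\rho}\Big)^2,
\]
by Cauchy--Schwarz. Recall that $0<\rho\le1$.

If $d$ is odd, then $a=1/2$ and $\kappa=1/8$. We have
\[
(1+a\rho)T=\frac{14+15\rho+4\rho^2}{12}\ge\frac{11}4\rho,\qquad\Big(\sqrt{\tfrac{11}4}+\sqrt{\tfrac32}\Big)^2=\tfrac{17}4+\sqrt{\tfrac{33}2}>8.
\]
If $d$ is even, then $a=1$ and $\kappa=1/12$. We have
\[
(1+a\rho)T=\frac{11+23\rho+12\rho^2}{10}\ge\frac92\rho,\qquad\Big(\sqrt{\tfrac92}+\sqrt2\Big)^2=\tfrac{25}2>12.
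\]
In both cases \eqref{eq:final} holds. So $\int_0^N\Xi\ge0$, which contradicts \eqref{eq:upper}.
\end{proof}

\end{document}
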